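# From atoms to linearized Griffith fracture in every dimension, without a small displacement assumption

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedrich and Schmidt derived a linearized Griffith energy from a planar mass-spring model, assuming that the deformations stay close to the identity. We remove this assumption. We prove compactness and Γ-convergence for all sequences of bounded energy, for finite-range pair interactions on Bravais lattices in any dimension $d\ge2$. We also linearize the nonlinear continuum Griffith energy in any dimension, without regularizing terms or a priori bounds. The proofs rest on two new estimates. The first is a geometric rigidity inequality for maps with a small jump set. The second says that most segments which miss the crack keep their length.

## 1. Introduction

### 1.1 Previous results

Friedrich and Schmidt [FS1] considered Lennard-Jones-type springs on the triangular lattice with spacing $\varepsilon$. They obtained an anisotropic linearized Griffith energy as a Γ-limit. Their lower bound assumes that $u_\varepsilon=(y_\varepsilon-\mathrm{id})/\sqrt\varepsilon$ converges in $L^1$ and that $\nabla u_\varepsilon$ is bounded in $L^2$ outside $O(1/\varepsilon)$ triangles. As they point out, this does not follow from an energy bound. The strongest later results known to me are the following.

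* Friedrich [F1] removed the smallness assumption for a continuum model with $d=2$, isotropic surface energy, and the constraint $\|y\|_\infty+\|\nabla y\|_\infty\le M$. The proof uses the planar rigidity estimate of [FS3].
* In arbitrary dimension, Friedrich [F3] proved linearization after adding a second-gradient term. He noted that higher-dimensional rigidity estimates seemed out of reach. Such terms are also used in [FSS, FMZ]. The three-dimensional atomistic result for voids in [FKZ] uses a curvature regularization.
* For unregularized lattices in higher dimensions, the limiting minimal energy is known under uniaxial tension [FS2].
* In arbitrary dimension, rigidity for maps with jumps is known for zero elastic energy [CGP]. Quantitative estimates are known in the geometrically linear setting [CCF, CCS].

### 1.2 Setting

Let $d\ge2$. We write $\mathcal H=\mathcal H^{d-1}$, and $\operatorname{Per}$ for perimeter in $\mathbb R^d$. A *rigid motion* is a map $a(x)=Rx+b$ with $R\in SO(d)$. For affine maps, $\|a\|=|\nabla a|+|a(0)|$. For the spaces $GSBV^p$ and $GSBD^2$ see [AFP, DM]. The exponent means that $\nabla y\in L^p$, respectively $e(u)\in L^2$, and that the jump set has finite measure. We put
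$$s_y=\operatorname{dist}(\nabla y,SO(d)).$$

Let $\Omega\subset\tilde\Omega$ be bounded Lipschitz domains and let $g:\mathbb R^d\to\mathbb R^d$ be Lipschitz. Boundary values are imposed on $D=\tilde\Omega\setminus\Omega$, which may be empty. For recovery sequences we assume that the edge of the Dirichlet boundary is negligible:
$$\mathcal H(\overline D\cap\overline\Omega\cap\partial\tilde\Omega)=0.\tag{1.1}$$

As in [F1], fragments may undergo different rigid motions. A *pair* $(u,\mathcal P)$ consists of $u\in GSBD^2(\tilde\Omega)$ and a Caccioppoli partition $\mathcal P=(P_j)$ of $\tilde\Omega$, that is, a partition with $\sum_j\operatorname{Per}(P_j)<\infty$. Its crack is
$$\Gamma(u,\mathcal P)=J_u\cup\Big(\tilde\Omega\cap\bigcup_j\partial^*P_j\Big).$$
The pair is *admissible* if $D\subset P_1$ and $u=g$ on $D$, up to null sets.

**Definition.** Given $\delta_k\to0$, we write $y_k\to(u,\mathcal P)$ if there are rigid motions $a_k^j$ such that
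$$\frac{(a_k^j)^{-1}\circ y_k-\mathrm{id}}{\delta_k}\to u\ \text{ in measure on }P_j,\qquad \frac{\|a_k^i-a_k^j\|}{\delta_k}\to\infty\ \text{ for }i\ne j .$$

For a quadratic form $\mathcal Q$ and a norm $\varphi$, set
$$\mathcal E(u,\mathcal P)=\int_\Omega\mathcal Q(e(u))\,dx+\int_{\Gamma(u,\mathcal P)}\varphi(\nu)\,d\mathcal H .$$
For the trivial partition we write $\mathcal E(u)$. Clearly $\mathcal E(u)\le\mathcal E(u,\mathcal P)$.

**The atomistic model.** Let $\mathcal L$ be a Bravais lattice with unit cell $Y$, and let $\mathcal T$ be an $\mathcal L$-periodic triangulation with vertex set $\mathcal L$. Let $\mathcal V\subset\mathcal L\setminus\{0\}$ be a finite set such that every edge of $\mathcal T$ is a translate of $[0,v]$ for some $v\in\mathcal V$. The potentials $W_v:[0,\infty)\to[0,\infty]$ are Borel and satisfy, with $\alpha_v,\beta_v\in(0,\infty)$,
$$W_v(1+r)=\tfrac{\alpha_v}2r^2+o(r^2),\qquad \inf_{|r-1|\ge c}W_v(r)>0\ \ \forall c>0,\qquad \lim_{r\to\infty}W_v(r)=\beta_v .$$
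As in [FS1], the orientation penalty $\chi:\mathbb R^{d\times d}\to[0,\infty]$ is bounded below by a positive constant near $O(d)\setminus SO(d)$. It vanishes near $SO(d)$ and near infinity.

A deformation $y:\varepsilon\mathcal L\cap\tilde\Omega\to\mathbb R^d$ is extended by zero to $\varepsilon\mathcal L$ and identified with its piecewise affine interpolation on $\varepsilon\mathcal T$. It is *admissible* if $y(x)=x+\sqrt\varepsilon g(x)$ at all atoms with $\operatorname{dist}(x,D)\le\varepsilon\max_{\mathcal V}|v|$. We call these atoms *clamped*. The energy is
$$E_\varepsilon(y)=\varepsilon^{d-1}\sum_{v\in\mathcal V}\ \sum_{x,\,x+\varepsilon v\in\varepsilon\mathcal L\cap\Omega}W_v\Big(\frac{|y(x+\varepsilon v)-y(x)|}{\varepsilon|v|}\Big)+\varepsilon^{d-1}\sum_{T\in\varepsilon\mathcal T,\ T\subset\Omega}\chi(\nabla y|_T).$$
The argument of $W_v$ is the *stretch* of the bond.

### 1.3 New results

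**Theorem 1 (atomistic model).** Let $\varepsilon_k\to0$ and $\delta_k=\sqrt{\varepsilon_k}$. With $\hat v=v/|v|$, set
$$\mathcal Q(G)=\frac1{2|Y|}\sum_{v\in\mathcal V}\alpha_v(G\hat v\cdot\hat v)^2,\qquad \varphi(\nu)=\frac1{|Y|}\sum_{v\in\mathcal V}\beta_v|v\cdot\nu| .$$

(a) Every admissible sequence with $\sup_kE_{\varepsilon_k}(y_k)<\infty$ has a subsequence converging to an admissible pair. If $D\neq\emptyset$, one can take $a_k^1=\mathrm{id}$.

(b) If the $y_k$ are admissible and $y_k\to(u,\mathcal P)$, then $\liminf_kE_{\varepsilon_k}(y_k)\ge\mathcal E(u,\mathcal P)$.

(c) For every admissible pair there are admissible $y_k\to(u,\mathcal P)$ with $E_{\varepsilon_k}(y_k)\to\mathcal E(u,\mathcal P)$.

(d) The infima of $E_{\varepsilon_k}$ over admissible deformations converge to $\min\{\mathcal E(u):u\in GSBD^2(\tilde\Omega),\ u=g\text{ on }D\}$. Almost minimizers converge, along subsequences, to pairs in which $u$ is a minimizer.

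For nearest neighbours on the triangular lattice, $E_\varepsilon$ and $\mathcal E(u)$ are exactly the functionals $\mathcal E^\chi_\varepsilon$ and $\mathcal E$ of [FS1]. Without a smallness assumption, $\chi$ cannot be dropped. Indeed, folding that lattice along two parallel lattice lines at distance about $\sqrt\varepsilon$ preserves all bond lengths, yet produces a jump in the limit.

**Theorem 2 (continuum model).** Let $\varphi$ be a norm. Let $W:\mathbb R^{d\times d}\to[0,\infty]$ be Borel and frame indifferent, with $W\ge c\operatorname{dist}^2(\cdot,SO(d))$ for some $c>0$ and $W(I+G)=\mathcal Q(\operatorname{sym}G)+o(|G|^2)$. Then, for any $\delta_k\to0$, statements (a)–(d) hold for the energies
$$\delta_k^{-2}\int_\Omega W(\nabla y)\,dx+\int_{J_y}\varphi(\nu)\,d\mathcal H .$$
Here the admissible maps are all $y\in GSBV^2(\tilde\Omega;\mathbb R^d)$ with $y=\mathrm{id}+\delta_kg$ on $D$.

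Both theorems rest on a nonlinear counterpart of the Korn inequality of [CCS].

**Theorem 3 (rigidity).** Let $A\subset\mathbb R^d$ be a bounded connected Lipschitz open set, and let $1<p<\infty$. There is $C=C(A,p)$ with the following property. For every $y\in GSBV^p(A;\mathbb R^d)$ there are a set $\omega\subset A$, a map $\bar y\in W^{1,p}(A;\mathbb R^d)$ and a rigid motion $a$ such that $\bar y=y$ a.e. in $A\setminus\omega$ and
$$\operatorname{Per}(\omega)+|\omega|^{\frac{d-1}d}\le C\,\mathcal H(J_y),\qquad \|\bar y-a\|_{W^{1,p}(A)}\le C\|s_y\|_{L^p(A)} .$$

**The main difficulty.** Integrating along a segment that misses the crack shows that its endpoints cannot move apart much. It does not show that they cannot approach each other, because the segment may bend. For small cracks we exclude this by slicing a generalized inverse (Section 3). For arbitrary cracks we use a multiscale argument (Section 5), which gives the sharp surface energy.

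**Borrowed ideas.** Using segments in the deformed configuration goes back to John [J]. Slicing from the vertices of a simplex is from [CCF]. Lipschitz truncation in $SBV$ is from [A], and Whitney-type gluing is used in the linear theory in [CCI]. The compactness statement is modelled on [F1, CC2]. Averaging over lattice translations is as in [Ch].

## 2. Standard facts

**(F1)** ([FJM]; see [CS] for $p\ne2$.) For $A,p$ as in Theorem 3 and $w\in W^{1,p}(A;\mathbb R^d)$, there is a rigid motion $a$ with $\|w-a\|_{W^{1,p}}\le C\|s_w\|_{L^p}$.

**(F2)** If $b$ is affine and $|b|\le m$ on a subset of $B_r$ of measure at least $cr^d$, then $\sup_{B_r}|b|+r|\nabla b|\le C(c,d)\,m$.

**(F3)** ([DCL].) For each $\theta>0$ there are $\eta,C>0$ such that, if $y\in GSBV^p(B_r;\mathbb R^d)$ and $\mathcal H(J_y)\le\eta r^{d-1}$, then for some $b\in\mathbb R^d$
$$\Big|\Big\{|y-b|>Cr^{1-d}\int_{B_r}|\nabla y|\Big\}\Big|\le\theta|B_r| .$$

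**(F4)** (See [F2].) Let $Q$ be a cube, $f\in GSBV^2(Q;\mathbb R^m)$ and $t>0$. There are a partition $(E_j)$ of $Q$ and constants $c_j$ with $|f-c_j|\le Ct$ on $E_j$ and
$$\sum_j\operatorname{Per}(E_j)\le C\Big(\operatorname{Per}(Q)+\mathcal H(J_f)+t^{-1}\int_Q|\nabla f|\Big).$$
This follows from the coarea formula by cutting each component at a suitable translate of $t\mathbb Z$.

**(F5)** For a finite measure $\mu$, let $U(\mu,\eta)=\{x:\mu(B_\rho(x))>\eta\rho^{d-1}\text{ for some }\rho>0\}$. By Vitali's lemma this open set is covered by countably many balls whose radii satisfy $\sum r_i^{d-1}\le5^{d-1}\mu(\mathbb R^d)/\eta$.

**(F6)** ([AFP], [DM].) Let $|\xi|=1$. On almost every line in direction $\xi$, a map $y\in GSBV^p$ is piecewise absolutely continuous with derivative $\nabla y\,\xi$. It jumps by $\pm[y]$ at the points of $J_y$ and nowhere else. For $u\in GSBD^2$ and almost every $\xi$, the slices of $u\cdot\xi$ are likewise piecewise absolutely continuous and jump exactly on $J_u$. For rectifiable $\Gamma$,
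$$\int\#\big([x,x+h\xi]\cap\Gamma\big)\,dx=h\int_\Gamma|\nu\cdot\xi|\,d\mathcal H .$$

**(F7)** ([DM, Theorem 11.3].) If $u_n\in GSBD^2$ converge in measure to an a.e. finite map $u$, and $\|e(u_n)\|_{L^2}+\mathcal H(J_{u_n})$ is bounded, then $u\in GSBD^2$.

The next two facts are used only for recovery sequences.

**(F8)** ([CC1, Theorem 1.1].) For $w\in GSBD^2(\tilde\Omega)$ there are $z_n\in SBV^2\cap L^\infty$ with $\nabla z_n\in L^\infty$ such that $z_n\to w$ in measure, $e(z_n)\to e(w)$ in $L^2$, and $\mathcal H(J_{z_n}\triangle J_w)\to0$.

**(F9)** ([CCS].) For $z\in GSBD^2(B_r)$ there are an affine map $b$ and a set $\omega\subset B_r$ with $\operatorname{Per}(\omega)\le C\mathcal H(J_z)$ and $\|z-b\|_{L^2(B_r\setminus\omega)}\le Cr\|e(z)\|_{L^2(B_r)}$.

## 3. Proof of Theorem 3

In this section $\mu=\mathcal H\llcorner J_y$, and $\mathcal M$ is the Hardy–Littlewood maximal operator.

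**Lemma 3.1.** For each $\theta\in(0,1)$ there are $\eta,C_\theta>0$, depending only on $d$ and $\theta$, with the following property. If $y\in GSBV^p(B_{9r};\mathbb R^d)$ and $\mathcal H(J_y)\le\eta r^{d-1}$, then some rigid motion $a$ satisfies
$$\Big|\Big\{x\in B_r:|y-a|>C_\theta\, r^{1-d}\int_{B_{9r}}s_y\Big\}\Big|\le\theta|B_r| .$$

*Proof.* Let $r=1$ and $m=\int_{B_9}s_y$. We will choose $\eta$ small in terms of $d$ and $\theta$. If $m\ge\eta$, the claim follows from (F3) with $a(x)=x+b$. So assume $m\le\eta$. Below, $C$ depends only on $d$.

*Step 1: a Lipschitz map.* Let $\eta_0$ be the threshold in (F3) for the fraction $2^{-d-2}$. By (F5), $U(\mu,\eta_0)$ lies in a union $V$ of balls with $\sum r_i^{d-1}\le C\eta$. In particular $|V|\le C\eta$. The set $E=\{\mathcal M(s_y1_{B_9})>1\}$ has measure at most $Cm$.

For $x\in B_3\setminus(V\cup E)$ and $\rho\le6$, (F3) gives $b_{x,\rho}$ such that $|y-b_{x,\rho}|\le C\rho$ outside a fraction $2^{-d-2}$ of $B_\rho(x)$. Comparing on overlaps, we obtain $|b_{x,\rho}-b_{x,\rho/2}|\le C\rho$. For two such points and $\rho=|x-x'|$, we likewise obtain $|b_{x,\rho}-b_{x',\rho}|\le C\rho$. At points of approximate continuity, $b_{x,\rho}\to y(x)$ as $\rho\to0$. Hence $y$ agrees a.e. on $B_3\setminus(V\cup E)$ with a $C$-Lipschitz map $w:\overline{B_3}\to\mathbb R^d$, and
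$$\int_{B_3\setminus V}s_w\le Cm,\qquad \int_{B_3}s_w\le C\eta.\tag{3.1}$$

By (F1) and the Lipschitz bound, $w$ is uniformly close to a rigid motion, with an error that tends to $0$ with $\eta$. After composing $y$ and $w$ with its inverse, we may assume that $\sup_{B_3}|w-\mathrm{id}|$ is as small as we wish. Then $w(B_1)\subset B_2$, $w^{-1}(B_2)\Subset B_3$, and $\deg(w,B_3,\cdot)=1$ on $B_2$. The degree formula for Lipschitz maps [FG] gives
$$\sum_{x\in w^{-1}(z)}\operatorname{sgn}\det\nabla w(x)=1\ \text{ for a.e. }z\in B_2,\qquad w_\#(\det\nabla w\,dx)=dz\ \text{ on }B_2.\tag{3.2}$$

*Step 2: a generalized inverse.* Define
$$X(z)=\sum_{x\in w^{-1}(z)}x\,\operatorname{sgn}\det\nabla w(x).$$
By the area formula, $X\in L^1(B_2;\mathbb R^d)$. For $\zeta\in C_c^\infty(B_2)$, the area formula and $\operatorname{div}\operatorname{cof}\nabla w=0$ give
$$\int X_i\,\partial_j\zeta\,dz=\int x_i\sum_l(\operatorname{cof}\nabla w)_{jl}\,\partial_l(\zeta\circ w)\,dx=-\int(\operatorname{cof}\nabla w)_{ji}\,\zeta(w)\,dx .$$
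So $X\in BV(B_2;\mathbb R^d)$, with derivative $w_\#((\operatorname{cof}\nabla w)^T dx)$.

On bounded sets of matrices,
$$\|\operatorname{cof}F\|_{\rm op}\le\det F+C\operatorname{dist}(F,SO(d)),$$
because $\|\operatorname{cof}F\|_{\rm op}-\det F$ is locally Lipschitz and vanishes on $SO(d)$. Combining this with (3.2), we get for every unit vector $\xi$
$$|\partial_\xi X|\le dz+C\,w_\#(s_w\,dx),\qquad |\partial_\xi w|\le(1+s_w)\,dx.\tag{3.3}$$

*Step 3: neither map increases distances.* Let $(Z,B)$ be $(w,B_1)$ or $(X,B_2)$. By (3.1) and (3.3), we have $|\partial_\xi Z|\le dz+\lambda$ on $B\setminus V'$, where $\lambda$ is a measure of mass at most $Cm$. Here $V'$ is a union of balls with $\sum r_i^{d-1}\le C\eta$ that covers $V$, respectively $w(V\cap B_3)$.

Fix $h\in\mathbb R^d$ and consider the points $z$ with $[z,z+h]\subset B$. Those whose segment meets $V'$ form a set of measure at most $C\eta$. By slicing, the integral of $(|Z(z+h)-Z(z)|-|h|)^+$ over the others is at most $|h|\lambda(B)$. Chebyshev's inequality and integration in $h$ give
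$$\big|\{(z,z')\in B\times B:\ |Z(z)-Z(z')|>|z-z'|+m/\eta\}\big|\le C\eta.\tag{3.4}$$

*Step 4: most distances are preserved.* Let $N\subset B_3$ be the set where $w$ is not differentiable or $\det\nabla w\le\frac12$. By (3.1), $|N|\le C\eta$. Choose a Borel set $S\subset B_2$ with $|S|\le C\eta$ that contains $w(N)\cap B_2$ and the null set in (3.2). Then
$$\tfrac12|w^{-1}(S)\setminus N|\le\int_{w^{-1}(S)}\det\nabla w+C|N|=|S|+C|N| .$$
Thus $G=B_1\setminus w^{-1}(S)$ satisfies $|B_1\setminus G|\le C\eta$.

By (3.2), each point of $B_2\setminus S$ has exactly one preimage. Hence $X\circ w=\mathrm{id}$ on $G$, and $w_\#(1_G\,dx)\le2\,dz$. We can therefore pull back (3.4) for $X$ to $G\times G$ and combine it with (3.4) for $w$. Outside a set of measure $C\eta$, all pairs $(x,x')\in B_1\times B_1$ satisfy
$$y=w\text{ at }x\text{ and }x',\qquad\big||y(x)-y(x')|-|x-x'|\big|\le\tau:=m/\eta\le1.\tag{3.5}$$

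*Step 5: conclusion.* By Fubini's theorem there are points $x_0,x_1,\dots,x_d$, within $1/(8d)$ of $0,e_1/2,\dots,e_d/2$, with two properties. First, (3.5) holds for all pairs $(x_i,x_j)$. Second, it holds for all pairs $(x,x_i)$ when $x$ lies outside a set of measure $C\eta$. For such $x$, and for $x=x_j$, polarization gives
$$(y(x)-y(x_0))\cdot(y(x_i)-y(x_0))=(x-x_0)\cdot(x_i-x_0)+O(\tau).$$
Define the matrix $F$ by $F(x_i-x_0)=y(x_i)-y(x_0)$. It is close to $I$, and
$$F^TF=I+O(\tau),\qquad F^T(y(x)-y(x_0))=x-x_0+O(\tau).$$
So $F=R+O(\tau)$ for some $R\in SO(d)$, and $y(x)=y(x_0)+R(x-x_0)+O(\tau)$. It remains to choose $\eta$ with $C\eta\le\theta|B_1|$. ∎

**Lemma 3.2.** For $A$ as in Theorem 3 there are $\Lambda\ge1$ and $r_0>0$ such that the following holds. For each $\theta>0$ there are $\eta,C>0$ such that, if $x\in A$, $r\le r_0$ and $\mu(B_{\Lambda r}(x))\le\eta r^{d-1}$, then some rigid motion $a$ satisfies
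$$\Big|\Big\{x'\in A\cap B_r(x):|y-a|>Cr^{1-d}\int_{A\cap B_{\Lambda r}(x)}s_y\Big\}\Big|\le\theta r^d .$$

*Proof.* Since $A$ is Lipschitz, for suitable $\Lambda,r_0$ there is a $\Lambda$-bi-Lipschitz map $\Phi$ on $Q=(-r,r)^d$ with
$$A\cap B_r(x)\subset\Phi(Q)\subset A\cap B_{\Lambda r}(x).$$
Choose $\kappa=\kappa(\theta,\Lambda,d)$ so that the connected set $\Phi((1-\kappa)Q)$ omits a part of $\Phi(Q)$ of measure at most $\theta r^d/2$. Cover this set by a bounded number of balls centred in it, of radius $\kappa r/(36\Lambda)$. Apply Lemma 3.1 to the doubled balls, with a sufficiently small exceptional fraction.

If two of the balls meet, (F2) shows that their rigid motions differ on $\Phi(Q)$ by at most $Cr^{1-d}\int_{\Phi(Q)}s_y$. By connectedness this holds for any two of the balls. So any one of these rigid motions has the required property. ∎

*Proof of Theorem 3.* We may assume that $\mathcal H(J_y)$ is smaller than a constant depending on $A$. Otherwise take $\omega=A$ and $\bar y=a=\mathrm{id}$.

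Let $c_0=1/(100\Lambda)$ and $U=U(\mu,\eta_1)$, with $\eta_1=\eta_1(A)$ chosen below. Let $\omega$ be the intersection of $A$ with the union of the balls from (F5). It satisfies the asserted bounds, and $|A\setminus\omega|>0$.

For small $\tau>0$ set $\rho(x)=c_0(\tau+\operatorname{dist}(x,\mathbb R^d\setminus U))$. This function is $c_0$-Lipschitz, and $4\rho\le r_0$ by our smallness assumption. Choose a maximal family of points $x_i\in A$ for which the balls $B(x_i,\rho_i/4)$, $\rho_i=\rho(x_i)$, are disjoint. Put $B_i=B(x_i,\rho_i)$. Then:

* the balls $\frac34B_i$ cover $A$;
* the balls $4\Lambda B_i$ have bounded overlap;
* if $B_i\cap B_j\ne\emptyset$, then $\rho_i$ and $\rho_j$ are comparable and $B_j\subset4B_i$.

Take a partition of unity $(\zeta_i)$ on $A$, subordinate to $(B_i)$, with $|\nabla\zeta_i|\le C/\rho_i$.

There is a point $z\notin U$ with $|z-x_i|\le\rho_i/c_0$. Therefore
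$$\mu(4\Lambda B_i)\le\mu(B(z,2\rho_i/c_0))\le\eta_1(2\rho_i/c_0)^{d-1}.$$
Fix $\theta=\theta(A)$ small, and then $\eta_1$ so small that Lemma 3.2 applies to every ball $4B_i$. We obtain rigid motions $a_i$ with
$$|y-a_i|\le C\rho_im_i,\qquad m_i:=\rho_i^{-d}\int_{A\cap4\Lambda B_i}s_y,$$
on $A\cap4B_i$ outside a set of measure $\theta(4\rho_i)^d$. Since $|A\cap B_j|\ge c\rho_j^d$, (F2) gives, whenever $B_i\cap B_j\neq\emptyset$,
$$\sup_{B_i}|a_i-a_j|+\rho_i|\nabla a_i-\nabla a_j|\le C\rho_i(m_i+m_j).$$
Hence $y_\tau=\sum_i\zeta_ia_i$ satisfies $|\nabla y_\tau-\nabla a_i|\le C\sum_{B_j\cap B_i\ne\emptyset}m_j$ on $A\cap B_i$. Jensen's inequality and bounded overlap give $\|s_{y_\tau}\|_{L^p}\le C\|s_y\|_{L^p}$. By (F1) there are rigid motions $a_\tau$ with
$$\|y_\tau-a_\tau\|_{W^{1,p}(A)}\le C\|s_y\|_{L^p(A)} .\tag{3.6}$$

Let $x\in A\setminus U$ be a point of approximate continuity of $y$ with $\mathcal M(s_y1_A)(x)<\infty$. The balls $B_i$ containing $x$ have radii comparable to $\tau$, and their $m_i$ stay bounded. By (F2), $a_i(x)\to y(x)$ for these balls as $\tau\to0$. So $y_\tau\to y$ a.e. in $A\setminus\omega$. By (3.6) and (F2), the $a_\tau$ are bounded. Subsequential weak limits $\bar y$ of $y_\tau$ and $a$ of $a_\tau$ prove the theorem. ∎

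By scaling, on a cube $q$ of side $r$ and for $p=2$, we get
$$\begin{gathered}\int_q|\nabla\bar y-\nabla a|^2+r^{-2}|\bar y-a|^2\le C\int_qs_y^2,\\ \operatorname{Per}(\omega)\le C\mu(q),\qquad|\omega|\le C\min\{r\mu(q),\ \mu(q)^{\frac d{d-1}}\}.\end{gathered}\tag{3.7}$$

## 4. Compactness

Let $\delta_k\to0$, and let $y_k\in GSBV^2(\tilde\Omega;\mathbb R^d)$ satisfy
$$\mathcal H(J_{y_k})+\delta_k^{-2}\int_{\tilde\Omega}s_{y_k}^2\le M.\tag{4.1}$$

Consider the dyadic cubes $q$ whose open concentric triple $q^*$ lies in $\tilde\Omega$. By (3.7) there are sets $\omega_k^q$, rigid motions $a_k^q$ and maps $w_k^q$, bounded in $H^1(q^*)$, such that
$$y_k=a_k^q\circ(\mathrm{id}+\delta_kw_k^q)\quad\text{on }q^*\setminus\omega_k^q.\tag{4.2}$$
Pass to a diagonal subsequence such that, for every $q$, we have $w_k^q\to w^q$ weakly in $H^1$ and a.e., and $1_{\omega_k^q}\to1_{\omega^q}$ a.e. Summing (3.7) over the cubes of side $r$ gives
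$$\sum_q\Big(\operatorname{Per}(\omega^q)+r^{-1}|\omega^q|+\int_{q^*}|\nabla w^q|^2\Big)\le CM.\tag{4.3}$$
In particular, the sets $S_q=q^*\setminus\omega^q$, taken over all sizes, cover almost all of $\tilde\Omega$.

**Proposition 4.1.** A further subsequence converges to a pair. Moreover, whenever $y_k\to(u,\mathcal P)$, we have $e(u)=e(w^q)$ a.e. on $S_q$.

*Proof.* Pass to a subsequence such that, for any two cubes $q,q'$, the affine maps $\delta_k^{-1}((a_k^{q'})^{-1}\circ a_k^q-\mathrm{id})$ either converge or tend to infinity in norm. Their norm equals $\|a_k^q-a_k^{q'}\|/\delta_k$. So convergence defines an equivalence relation $q\sim q'$. The limits have skew-symmetric gradient. If $|S_q\cap S_{q'}|>0$, then $q\sim q'$ by (4.2) and (F2).

For each class $j$, let $P_j$ be the union of its sets $S_q$, and let $a_k^j$ be the rigid motions of one representative. By (4.2), $\delta_k^{-1}((a_k^j)^{-1}\circ y_k-\mathrm{id})$ converges a.e. on $P_j$ to a map $u$. On each $S_q$ we have
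$$u=w^q+b^q,\qquad b^q\text{ affine with skew-symmetric gradient}.\tag{4.4}$$

Let $X_r$ be the union of our cubes of side $r$, minus the union of their sets $\omega^q$. By (4.3) and the Lipschitz regularity of $\tilde\Omega$, we have $\operatorname{Per}(X_r)\le C$ and $|\tilde\Omega\setminus X_r|\le Cr$. The open cubes $q^*$ of this generation cover $\overline{X_r}$, and $X_r\cap q^*\subset S_q$. Therefore
$$\sum_j\operatorname{Per}(P_j\cap X_r)=\operatorname{Per}(X_r)\le C.$$
For the same reason $u1_{X_r}\in GSBD^2(\tilde\Omega)$, with jump set in $\partial^*X_r$ and $\|e(u1_{X_r})\|_{L^2}^2\le CM$. Let $r\to0$. Lower semicontinuity of the perimeter and (F7) show that $(u,(P_j))$ is a pair.

Finally, let $(u,\mathcal P)$ be any limit, with rigid motions $a_k^j$. If $|S_q\cap P_j|>0$, then (F2) gives $\|a_k^q-a_k^j\|=O(\delta_k)$. So a formula of the form (4.4) holds on $S_q\cap P_j$, and $e(u)=e(w^q)$ a.e. there. ∎

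## 5. Segments that miss the crack

Write $J_y^\tau=\{x\in J_y:|[y](x)|>\tau\}$. In this section $Q_0=(0,1)^d$, $Q=(-2,2)^d$ and $Q'=(-6,6)^d$.

### 5.1 Piecewise rigidity with exponent 2/3

**Lemma 5.1.** Let $0<t\le1$. Suppose $y\in GSBV^2(Q';\mathbb R^d)$ satisfies $\mathcal H(J_y)\le\Lambda$ and $\int_{Q'}s_y^2\le\Lambda t^3$. Then there are a partition $(E_j)$ of $Q$ and rigid motions $a_j$, with gradients $R_j$, such that
$$\sum_j\operatorname{Per}(E_j)\le C,\qquad\sum_j\int_{E_j}|\nabla y-R_j|\le Ct,\qquad|y-a_j|\le Ct\ \text{ on }E_j .$$
Here $C=C(d,\Lambda)$.

*Proof.* Let $r_k=2^{-k}$, and choose $n$ with $r_n\le t<2r_n$. For $0\le k\le n$ and $z\in r_k\mathbb Z^d\cap\overline Q$, apply (3.7) on $q_{k,z}=z+(-4r_k,4r_k)^d$. This gives a rotation $R_{k,z}$. Let $F_k:Q\to\mathbb R^{d\times d}$ be the piecewise multilinear interpolation of these nodal values.

The exceptional sets of generation $n$ have total volume at most $Cr_n$, and $|\nabla y-R_{n,z}|\le C+s_y$ on them. Thus
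$$\|\nabla y-F_n\|_{L^1(Q)}\le Ct.\tag{5.1}$$

Fix a small $\eta=\eta(d)$. Let $N_k$ be the union of the closures of the cubes $q_{k,z}$ with $\mathcal H(J_y\cap q_{k,z})>\eta r_k^{d-1}$. There are at most $Cr_k^{1-d}$ such cubes. Put
$$\sigma_k(x)^2=r_k^{-d}\int_{Q'\cap(x+(-5r_k,5r_k)^d)}s_y^2,\qquad\text{so that}\quad\|\sigma_k\|_{L^2}\le Ct^{3/2}.$$
The cubes of the nodes that contribute to $F_k(x)$ or $F_{k+1}(x)$ all contain $x+(-r_k,r_k)^d$. If two of them satisfy the smallness condition, their exceptional sets fill at most half of that cube. Comparing their rotations by (3.7) gives
$$|\nabla F_k|\le C\sigma_k/r_k\ \text{ off }N_k,\qquad|F_{k+1}-F_k|\le C\sigma_k\ \text{ off }N_k\cup N_{k+1}.\tag{5.2}$$

For $0\le k<n$ set $\psi_k=\min\{1,\operatorname{dist}(\cdot,N_k\cup N_{k+1})/r_k\}$. Then $|\{\psi_k\ne1\}|\le Cr_k$. Define
$$G=F_n-\sum_{k<n}\psi_k(F_{k+1}-F_k).$$
By (5.1) and (5.2), $\|G-\nabla y\|_{L^1(Q)}\le Ct+Cnt^{3/2}\le Ct$. With $\psi_{-1}=0$ and $\psi_n=1$, summation by parts yields
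$$\nabla G=\sum_{k=0}^n(\psi_k-\psi_{k-1})\nabla F_k-\sum_{k<n}(F_{k+1}-F_k)\otimes\nabla\psi_k .$$
For $k<n$, the factor $\psi_k-\psi_{k-1}$ vanishes on $N_k$, and $\nabla\psi_k$ vanishes a.e. on $N_k\cup N_{k+1}$. So on $Q\setminus N_n$ the terms of index $k$ are bounded by $C\sigma_k/r_k$. They vanish outside a set of measure $Cr_k$. By Cauchy–Schwarz,
$$\int_{Q\setminus N_n}|\nabla G|\le C\sum_{k\le n}r_k^{-1/2}t^{3/2}\le Ct .$$

We have $|N_n|\le Ct$ and $\operatorname{Per}(N_n)\le C$. Applying (F4) to $G1_{Q\setminus N_n}$ therefore gives a partition of total perimeter at most $C$, and a matrix field constant on its pieces at $L^1$-distance at most $Ct$ from $\nabla y$. Since $\|s_y\|_{L^1}\le Ct$, we may replace each value by a nearest rotation. Call the resulting field $R(x)$. Now apply (F4) to $y(x)-R(x)x$, and take the common refinement of the two partitions. ∎

### 5.2 One step

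For a unit vector $\xi$ and $\ell>0$, define
$$\Theta_\ell(x)=|\nabla y(x+\ell\xi)-\nabla y(x)|+\Big|\frac{y(x+\ell\xi)-y(x)}\ell-\nabla y(x)\xi\Big| .$$

**Lemma 5.2.** Under the assumptions of Lemma 5.1, for each $\sigma>0$ there is $K_0=K_0(d,\Lambda,\sigma)$ such that
$$\big|\{x\in Q_0:\ [x,x+\xi]\cap J_y^t=\emptyset,\ \ \Theta_1(x)>K_0t\}\big|\le\sigma .$$

*Proof.* Take $E_j,a_j,R_j$ from Lemma 5.1, with the pieces ordered by decreasing volume.

Suppose $R_i\ne R_j$. Let $\Pi_{ij}$ be the orthogonal projection onto an invariant two-plane on which $R_i^TR_j$ rotates by its largest angle. For a suitable point $z_{ij}$,
$$|a_j(x)-a_i(x)|\ge c\,|R_j-R_i|\,|\Pi_{ij}(x-z_{ij})| .\tag{5.3}$$
The unit vector field $\Pi_{ij}(x-z_{ij})/|\Pi_{ij}(x-z_{ij})|$ has divergence $|\Pi_{ij}(x-z_{ij})|^{-1}$. So the divergence theorem gives
$$\int_{E_j}\frac{|R_j-R_i|}{t+|a_j-a_i|}\,dx\le C\operatorname{Per}(E_j).\tag{5.4}$$
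This is trivially true also when $R_i=R_j$.

Set $f_i=\log(1+|y-a_i|/t)$. On $E_j$ we have $t+|a_j-a_i|\le C(t+|y-a_i|)$, and hence
$$|\nabla f_i|\le\frac{|\nabla y-R_j|}t+C\frac{|R_j-R_i|}{t+|a_j-a_i|}.$$
By Lemma 5.1 and (5.4), $\int_Q|\nabla f_i|\le C$. If $[x,x+\xi]$ misses $J_y^t$, each jump of $f_i$ on this segment has size at most $1$. Thus, for a.e. such $x$,
$$|f_i(x+\xi)-f_i(x)|\le H_i(x):=\int_0^1|\nabla f_i(x+s\xi)|\,ds+\#([x,x+\xi]\cap J_y).$$
By (F6), $\int_{Q_0}H_i\le C$.

The isoperimetric inequality gives $\sum_{j>n}|E_j|\le C|E_{n+1}|^{1/d}\le Cn^{-1/d}$. Choose first $n$ and then $L$ large, depending only on $d,\Lambda,\sigma$. Outside a subset of $Q_0$ of measure $\sigma$, the following then hold, with $x'=x+\xi$:

* $x\in E_i$ and $x'\in E_j$ for some $i,j\le n$, and $H_i(x)\le L$;
* $|\nabla y(x)-R_i|+|\nabla y(x')-R_j|\le Lt$;
* either $R_i=R_j$ or $|\Pi_{ij}(x'-z_{ij})|\ge1/L$.

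Suppose also that the segment misses $J_y^t$. Since $f_i(x)\le C$, we get $|y(x')-a_i(x')|\le Ce^Lt$. Hence $|a_j(x')-a_i(x')|\le Ce^Lt$, and (5.3) gives $|R_j-R_i|\le CLe^Lt$. These bounds imply $\Theta_1(x)\le CLe^Lt$. ∎

### 5.3 Many steps

**Proposition 5.3.** For all $M,\sigma>0$ there is $K=K(d,M,\sigma)$ with the following property. Let $A$ be bounded and open, and let $y\in GSBV^2(A;\mathbb R^d)$ satisfy $\mathcal H(J_y)+\delta^{-2}\int_As_y^2\le M$. Let $h\ge\delta^2$ and $|\xi|=1$. Then the set of $x\in A$ with $\operatorname{dist}(x,\partial A)>10dh$ such that
$$[x,x+h\xi]\cap J_y^{\delta\sqrt h}=\emptyset\quad\text{and}\quad\big||y(x+h\xi)-y(x)|-h\big|>K\delta\sqrt h$$
has measure at most $\sigma h$.

*Proof.* Set $N=\lfloor h^{1/4}\delta^{-1/2}\rfloor$, $t=1/N$ and $\ell=th$. Then
$$\delta\sqrt h\le t^2h=t\ell\le4\delta\sqrt h,\qquad\delta^2\le t^4h=t^3\ell.\tag{5.5}$$
Consider the cubes $q=z+\ell Q_0$, $z\in\ell\mathbb Z^d$, for which $q'=z+\ell Q'\subset A$. Let $A_\ell$ be their union, and put
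$$m_q=\ell^{1-d}\Big(\mathcal H(J_y\cap q')+\delta^{-2}\int_{q'}s_y^2\Big),\qquad\text{so that}\quad\sum_qm_q\le CM\ell^{1-d}.$$
Apply (3.7) on $q'$, with exceptional set $\omega_q$, and let $Z=\bigcup_q\big(q\cap(\omega_q\cup(\omega_q-\ell\xi))\big)$. Then
$$|Z|\le CM\ell,\qquad|Z\cap q|\le C\ell^dm_q^{\frac d{d-1}},\qquad\int_{A_\ell\setminus Z}\Theta_\ell^2\le CM\delta^2.\tag{5.6}$$

Let $Z'$ be the set of $x\in Z$ such that $[x,x+\ell\xi]$ misses $J_y^{\delta\sqrt h}$ and $\Theta_\ell(x)>K_0t$. We claim that, for a suitable $K_0=K_0(d,M,\sigma)$,
$$|Z'|\le\sigma\ell/3.\tag{5.7}$$
The cubes with $m_q>\Lambda$ have total volume at most $CM\ell/\Lambda$. By (5.6), the cubes with $m_q<1/\Lambda$ contribute at most $CM\ell\Lambda^{-1/(d-1)}$ to $|Z|$. Fix $\Lambda$ so that these two bounds sum to at most $\sigma\ell/6$.

At most $CM\Lambda\ell^{1-d}$ cubes remain. On each of them, (5.5) shows that the map $x\mapsto y(z+\ell x)/\ell$ satisfies the assumptions of Lemma 5.1. Moreover, jumps of size at most $\delta\sqrt h$ become jumps of size at most $t$. Lemma 5.2, with exceptional measure $\sigma/(6CM\Lambda)$, proves (5.7).

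For $x\in A$ with $\operatorname{dist}(x,\partial A)>10dh$, the points $x_i=x+i\ell\xi$, $0\le i<N$, lie in $A_\ell$ for a.e. $x$. For any $f\ge0$, the integral of $\sum_if(x_i)$ over such $x$ is at most $N\int_{A_\ell}f$. Apply this to $1_{Z'}$, to $1_Z$, and to $s_y^2+\Theta_\ell^21_{A_\ell\setminus Z}$. By (5.5)–(5.7) and Chebyshev's inequality, outside a set of measure $\sigma h$ we have
$$x_i\notin Z'\ \ \forall i,\qquad\#\{i:x_i\in Z\}\le C_1,\qquad\frac1N\sum_i\big(s_y^2+\Theta_\ell^21_{A_\ell\setminus Z}\big)(x_i)\le C_1t^4 .$$
From here on, constants depend only on $d,M,\sigma$.

Suppose also that $[x,x+h\xi]$ misses $J_y^{\delta\sqrt h}$. Then
$$\sum_i\Theta_\ell(x_i)\le C_1K_0t+N\sqrt{C_1}\,t^2\le Ct .$$
Let $p_i=\nabla y(x_i)\xi$ and $\bar p=N^{-1}\sum_ip_i$. Telescoping gives
$$|p_i-\bar p|\le Ct,\qquad|y(x+h\xi)-y(x)-h\bar p|\le Ct\ell .$$
Since $\big||p_i|-1\big|\le s_y(x_i)$, we also have
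$$|\bar p|^2=\frac1N\sum_i|p_i|^2-\frac1N\sum_i|p_i-\bar p|^2=1+O(t^2).$$
Therefore $\big||y(x+h\xi)-y(x)|-h\big|\le Ct^2h\le4C\delta\sqrt h$. ∎

### 5.4 Lower semicontinuity of the crack

**Proposition 5.4.** Assume (4.1) and $y_k\to(u,\mathcal P)$. Let $\Gamma=\Gamma(u,\mathcal P)$ and $0\le\tau_k=o(\delta_k)$. For every open $A\subset\tilde\Omega$ and every unit vector $\xi$,
$$\int_{\Gamma\cap A}|\nu\cdot\xi|\,d\mathcal H\le\liminf_k\int_{J_{y_k}^{\tau_k}\cap A}|\nu\cdot\xi|\,d\mathcal H.\tag{5.8}$$

*Proof.* Pass to a subsequence that realizes the lower limit for the given direction, and along which the convergence to $u$ holds a.e. Both sides of (5.8) are Lipschitz in $\xi$. It therefore suffices to prove (5.8) for a.e. $\xi$ along a further subsequence.

For $i\ne j$, write $(a_k^i)^{-1}\circ a_k^j(x)=R_kx+b_k$. Consider the polynomials
$$\pi_k(x,x')=|a_k^j(x')-a_k^i(x)|^2-|x'-x|^2=2x\cdot(I-R_k)x'+2b_k\cdot(R_kx'-x)+|b_k|^2 .$$
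The norm of the coefficients of $\pi_k$ is comparable to
$$n_k=|R_k-I|+|b_k|+|b_k|^2\ge c(1+|b_k|)\|a_k^i-a_k^j\| .$$
Along a diagonal subsequence, for all $i\neq j$, $\pi_k/n_k$ converges to a nonzero polynomial. Its zero set is null. Divide $\pi_k$ by the sum of the two distances, which is at most $C(1+|b_k|)$, and use $|y_k-a_k^i|=O(\delta_k)$ pointwise on $P_i$. It follows that
$$\Delta_k(x,x'):=\delta_k^{-1}\big||y_k(x')-y_k(x)|-|x'-x|\big|\to\infty\quad\text{for a.e. }(x,x')\in P_i\times P_j .$$
For a.e. pair in a single piece, Taylor expansion gives
$$\Delta_k(x,x')\to\frac{|(u(x')-u(x))\cdot(x'-x)|}{|x'-x|}.$$
By Fubini's theorem, for a.e. $\xi$ these limits hold with $x'=x+h\xi$, for a.e. $h>0$ and a.e. $x$. Fix such a $\xi$ for which (F6) also applies to $u$.

Let $A'\Subset A$ be open and $\sigma>0$, and take $K$ from Proposition 5.3. Let $T_h$ be the set of $x\in A'$ such that either $x$ and $x+h\xi$ lie in different pieces, or $|(u(x+h\xi)-u(x))\cdot\xi|>K\sqrt h$. For fixed $h$ we eventually have $\tau_k\le\delta_k\sqrt h$. So for a.e. small $h$, Fatou's lemma, Proposition 5.3 and (F6) give
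$$|T_h|\le\liminf_k\big|\{x\in A':\Delta_k(x,x+h\xi)>K\sqrt h\}\big|\le\sigma h+h\liminf_k\int_{J_{y_k}^{\tau_k}\cap A}|\nu\cdot\xi|\,d\mathcal H .$$

On a.e. line in direction $\xi$, the set $\Gamma\cap A'$ is finite. At each of its points, either the piece changes or $u\cdot\xi$ jumps. For small $h$, the interval of length $h$ preceding such a point lies in $T_h$, up to a null set. Fatou's lemma gives
$$\liminf_{h\to0}\frac{|T_h|}h\ge\int_{\Gamma\cap A'}|\nu\cdot\xi|\,d\mathcal H.$$
Let $\sigma\to0$ and $A'\uparrow A$. ∎

## 6. Proof of (a) and (b)

### 6.1 The continuum model

An energy bound implies (4.1), so Proposition 4.1 gives a limit pair. If $D\ne\emptyset$, then $|D|>0$. By (F2), any piece that meets $D$ in positive measure has $\|a_k^j-\mathrm{id}\|=O(\delta_k)$. So there is exactly one such piece, which we call $P_1$. Along a subsequence, replacing $a_k^1$ by $\mathrm{id}$ adds an affine map to $u$ on $P_1$ and yields $u=g$ on $D$. This proves (a).

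For (b), pass to a subsequence that realizes the lower limit, assumed finite, and for which the construction of Section 4 applies. Let $S\subset S_q\cap\Omega$ be measurable, and set
$$G_k=\{x\in S\setminus\omega_k^q:|\nabla w_k^q|\le\delta_k^{-1/2}\}.$$
Then $|S\setminus G_k|\to0$, so $1_{G_k}e(w_k^q)\rightharpoonup1_Se(u)$ in $L^2$. By frame indifference,
$$\delta_k^{-2}W(\nabla y_k)\ge\mathcal Q(e(w_k^q))-o(1)|\nabla w_k^q|^2\quad\text{on }G_k .$$
Convexity gives the bulk lower bound on $S$. Up to a null set, $\Omega$ is a countable disjoint union of such sets, so the bound holds on $\Omega$.

For the surface term, write $\varphi(\nu)=\sup_n|\nu\cdot\xi_n|$. The set function $A\mapsto\liminf_k\int_{J_{y_k}\cap A}\varphi(\nu)\,d\mathcal H$ is superadditive on disjoint open sets. By Proposition 5.4 it dominates each measure $|\nu\cdot\xi_n|\,\mathcal H\llcorner\Gamma$. Hence it dominates $\varphi(\nu)\,\mathcal H\llcorner\Gamma$, by the lemma on suprema of measures [B, Lemma 15.2]. This proves (b).

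### 6.2 The atomistic model

Let $E_{\varepsilon_k}(y_k)\le C$. We abbreviate $\varepsilon=\varepsilon_k$ and $\delta=\delta_k$.

**Interpolation with jumps.** Call a simplex $T$ *good* if $T\subset\tilde\Omega$ and $s_{y_k}\le c_1$ on $T$, where $c_1$ is a small constant. Call it *bad* otherwise.

If $F$ is the gradient on $T$, the squared edge stretches determine $F^TF$ linearly. So on a good simplex, $s_{y_k}^2$ is bounded by a constant times the sum of the edge potentials. If $s_{y_k}>c_1$, the edge potentials and $\chi(F)$ sum to at least a positive constant: either some stretch is away from $1$, or $F$ is near $O(d)\setminus SO(d)$. Simplices contained in $\tilde\Omega$ but not in $\Omega$ have only clamped vertices, so $s_{y_k}\le C\delta$ on them. Consequently,
$$\#\{T\text{ bad}:T\cap\tilde\Omega\neq\emptyset\}\le C\varepsilon^{1-d},\qquad\sum_{T\text{ good}}\int_Ts_{y_k}^2\le C\varepsilon.\tag{6.1}$$

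Fix $v\in\mathcal V$, and complete it to $d$ linearly independent vectors of $\mathcal L$. They span a parallelepiped $Y'$ and generate a sublattice of index $|Y'|/|Y|$. Fix a coset $\mathcal L'$ of this sublattice, and a number $\rho>2\operatorname{diam}Y'$. Call a cell $x+\varepsilon Y'$, $x\in\varepsilon\mathcal L'$, *regular* if $B_{\rho\varepsilon}(x)$ is covered by good simplices. Define
$$\hat y_k=y_k\ \text{ on regular cells},\qquad\hat y_k=y_k(x)\ \text{ on every other cell }x+\varepsilon Y'.$$

At most $C\varepsilon^{1-d}$ irregular cells meet $\tilde\Omega$. Their total volume is $O(\varepsilon)=O(\delta^2)$. So by (6.1), $\hat y_k$ satisfies (4.1), and $|\{\hat y_k\ne y_k\}\cap\tilde\Omega|\to0$. Also $(y_k-\mathrm{id})/\delta\to g$ pointwise on $D$. Proposition 4.1 and the normalization in Section 6.1 prove (a).

For (b), let $y_k\to(u,\mathcal P)$ along a subsequence realizing the lower limit. Every interpolation $\hat y_k$ has the same limit. Let $\zeta_x$ be the hat function of $\varepsilon\mathcal T$ at $x$, so that $\int\zeta_x=\varepsilon^d|Y|$. Set
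$$f_k^v=\frac1{\varepsilon|Y|}\sum_{x,\,x+\varepsilon v\in\varepsilon\mathcal L\cap\Omega}W_v\Big(\frac{|y_k(x+\varepsilon v)-y_k(x)|}{\varepsilon|v|}\Big)\zeta_x .$$
Then $\sum_v\int f_k^v\le E_\varepsilon(y_k)$. We may assume that $f_k^v\,dx$ converges weakly\* to a measure $\lambda_v$. It suffices to prove
$$\lambda_v\ge\frac{\beta_v}{|Y|}|v\cdot\nu|\,\mathcal H\llcorner\Gamma,\qquad\lambda_v\ge\frac{\alpha_v}{2|Y|}(e(u)\hat v\cdot\hat v)^2\,1_\Omega\,dx .\tag{6.2}$$
Indeed, the two measures on the right are mutually singular, so $\lambda_v$ then dominates their sum.

**Surface bound.** Let $A\Subset\tilde\Omega$ be open, and put $\tau_k=\varepsilon^{3/4}=o(\delta)$. On the faces of a regular cell, the jump of $\hat y_k$ is at most $C\varepsilon$, since $y_k$ is $C$-Lipschitz on $B_{\rho\varepsilon}(x)$. So for large $k$, the set $J_{\hat y_k}^{\tau_k}$ consists of faces between two irregular cells.

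Consider such a face that meets $A$ and has $\nu\cdot v\ne0$. It separates cells based at $x$ and $x+\varepsilon v$, and the integral of $|\nu\cdot v|$ over it is $\varepsilon^{d-1}|Y'|$. The bond $(x,x+\varepsilon v)$ has stretch greater than $\varepsilon^{-1/4}/|v|$. Its endpoints are therefore not both clamped, so both lie in $\Omega$. Its energy is $\varepsilon^{d-1}(\beta_v+o(1))$.

By Proposition 5.4, the $v$-bonds of this coset near $A$ thus carry, in the limit, energy at least $\beta_v|Y'|^{-1}\int_{\Gamma\cap A}|v\cdot\nu|\,d\mathcal H$. Summing over the $|Y'|/|Y|$ cosets gives
$$\lambda_v(\overline A)\ge\frac{\beta_v}{|Y|}\int_{\Gamma\cap A}|v\cdot\nu|\,d\mathcal H.$$
Since $A$ is arbitrary, the first inequality in (6.2) follows.

**Bulk bound.** Apply Section 4 to one of the interpolations $\hat y_k$. Let $S\subset S_q$ be measurable with $S\Subset q^*\cap\Omega$. Put
$$u_k=\frac{(a_k^q)^{-1}\circ y_k-\mathrm{id}}\delta,\qquad p_k=\frac{u_k(\cdot+\varepsilon v)-u_k}{\varepsilon|v|}.$$
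By periodicity, $p_k$ is affine on each simplex. The stretch of the bond at a lattice point $x$ is $|\hat v+\delta p_k(x)|$. In a neighbourhood of $\overline S$, the function $p_k$ equals the corresponding difference quotient of $w_k^q$ outside sets that converge in measure to $\omega^q$. These difference quotients converge weakly in $L^2$ to $\nabla w^q\,\hat v$.

Let $G_k$ be the union of the simplices on which $\max|p_k|\le\delta^{-1/4}$. We claim that $|S\setminus G_k|\to0$. Any other simplex has at least a fraction $4^{-d}$ of its volume in $H_k=\{|p_k|>\frac12\delta^{-1/4}\}$. So at least half that fraction lies in $H_k\setminus\omega^q$, or at least half lies in $\omega^q$. Near $\overline S$ we have $|H_k\setminus\omega^q|\to0$, so simplices of the first kind have vanishing total volume. Almost every point of $S$ has density zero for $\omega^q$, so it eventually lies in no simplex of the second kind. This proves the claim.

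At the vertices of the simplices in $G_k$,
$$|\hat v+\delta p_k|=1+\delta\big(p_k\cdot\hat v+O(\delta^{1/2})\big).$$
The expansion of $W_v$ and Jensen's inequality give, uniformly on $S\cap G_k$,
$$f_k^v\ge\frac{\alpha_v-o(1)}{2|Y|}(p_k\cdot\hat v)^2-o(1).$$
By weak lower semicontinuity and Proposition 4.1,
$$\liminf_k\int_Sf_k^v\ge\frac{\alpha_v}{2|Y|}\int_S(e(u)\hat v\cdot\hat v)^2.$$
Every open subset of $\Omega$ is, up to a null set, a countable disjoint union of such sets $S$. The second inequality in (6.2) follows, and (b) is proved. ∎

## 7. Proof of (c) and (d)

**Lemma 7.1.** Let $w\in GSBD^2(\tilde\Omega)$ vanish on $D$. There are $w_n\in SBV^2\cap L^\infty$ with $\nabla w_n\in L^\infty$, each vanishing near $\overline D$, such that $w_n\to w$ in measure, $e(w_n)\to e(w)$ in $L^2$, and
$$\limsup_n\int_{J_{w_n}}\varphi(\nu)\,d\mathcal H\le\int_{J_w}\varphi(\nu)\,d\mathcal H .$$

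*Proof.* Take $z_n$ from (F8). Let $\Sigma=\partial\Omega\cap\tilde\Omega$, and fix small $\sigma,\theta>0$.

*Step 1: the unbroken part of $\Sigma$.* At $\mathcal H$-a.e. point of $\Sigma\setminus J_w$, the $(d-1)$-dimensional densities of $\Sigma$ and $J_w$ are $1$ and $0$. The Vitali–Besicovitch theorem gives finitely many disjoint open balls $B_i\Subset\tilde\Omega$, centred on $\Sigma$, with radii $r_i\le\theta$, such that
$$\mathcal H(J_w\cap B_i)<\theta r_i^{d-1},\qquad\sum_ir_i^{d-1}\le C,\qquad\mathcal H\Big(\Sigma\setminus\Big(J_w\cup\bigcup_iB_i'\Big)\Big)\le C\sigma .$$
Here $B_i'=(1-\sigma)B_i$. The union $B$ of the $B_i$ has volume at most $C\theta$.

For large $n$, apply (F9) to $z_n$ on $B_i$. The exceptional set $\omega_i$ has perimeter at most $C\theta r_i^{d-1}$, hence volume at most $C\theta r_i^d$. We have $|B_i\cap D|\ge cr_i^d$, and $z_n\to0$ in measure on $D$. So (F2) controls the affine map in (F9), and
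$$\|z_n\|_{L^2(B_i\setminus\omega_i)}\le Cr_i\|e(z_n)\|_{L^2(B_i)}+o(1)\qquad(n\to\infty).$$
Choose $\zeta_i\in C_c^\infty(B_i;[0,1])$ with $\zeta_i=1$ on $B_i'$ and $|\nabla\zeta_i|\le C/(\sigma r_i)$. Set
$$z_n'=\Big(1-\sum_i\zeta_i\Big)z_n\,1_{\tilde\Omega\setminus\bigcup_i\omega_i}.$$
This map vanishes on each $B_i'$ and equals $z_n$ outside $B$. Its additional jump set has measure at most $C\theta$, and
$$\limsup_n\|e(z_n')-e(w)\|_{L^2}\le C\sigma^{-1}\|e(w)\|_{L^2(B)} .$$

*Step 2: the rest of $\Sigma$.* The compact set $K=(\overline D\cap\overline\Omega)\setminus\bigcup_iB_i'$ lies in $\partial\Omega$. By (1.1) there is $\zeta\in C_c^1(\mathbb R^d;[0,1])$, equal to $1$ on $K$, with
$$\int_{\partial\Omega}\zeta\,\varphi(\nu)\,d\mathcal H\le\int_{J_w\cap\Sigma}\varphi(\nu)\,d\mathcal H+C\sigma .$$
Since $\Omega$ is Lipschitz, there are smooth open sets $\Omega_m\Subset\Omega$ converging to $\Omega$ in volume and perimeter. By Reshetnyak's continuity theorem, the $\varphi$-variation of $\zeta1_{\mathbb R^d\setminus\overline{\Omega_m}}$ in $\Omega$ tends to $\int_{\partial\Omega}\zeta\varphi(\nu)\,d\mathcal H$. The coarea formula then gives an open superlevel set $O\supset K$, with $|O\cap\Omega|$ arbitrarily small, such that
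$$\int_{\Omega\cap\partial^*O}\varphi(\nu)\,d\mathcal H\le\int_{J_w\cap\Sigma}\varphi(\nu)\,d\mathcal H+C\sigma .$$

The map $z_n'1_{\Omega\setminus O}$ vanishes near $\overline D$. Its surface energy is at most
$$\int_{J_{z_n}\cap\Omega}\varphi(\nu)\,d\mathcal H+\int_{J_w\cap\Sigma}\varphi(\nu)\,d\mathcal H+C(\sigma+\theta).$$
Let $|O\cap\Omega|\to0$, then $n\to\infty$, then $\theta\to0$, and finally $\sigma\to0$. A diagonal sequence proves the lemma. ∎

**Reduction.** It suffices to prove the following statement.

(R) *For each $u\in GSBD^2(\tilde\Omega)$ with $u=g$ on $D$, there are admissible $y_k$ such that $(y_k-\mathrm{id})/\delta_k\to u$ in measure and the upper limit of their energies is at most $\mathcal E(u)$.*

Indeed, let $(u,\mathcal P)$ be admissible. Choose a bounded sequence of distinct vectors $b_j$ with $b_1=0$, and set $u_n=u+n\sum_jb_j1_{P_j}$. Then $\mathcal E(u_n)\le\mathcal E(u,\mathcal P)$. Apply (R) to each $u_n$, and let $n=n_k\to\infty$ slowly. The diagonal sequence converges to $(u,\mathcal P)$, with $a_k^j=\mathrm{id}+\delta_kn_kb_j$. Together with (b), this gives (c).

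By Lemma 7.1 and another diagonal argument, it is enough to prove (R) for $u=g+w$, where $w\in SBV^2\cap L^\infty$, $\nabla w\in L^\infty$, and $w=0$ near $\overline D$. For Theorem 2, the choice $y_k=\mathrm{id}+\delta_ku$ works, by Taylor expansion.

**Proof of (R) for the atomistic model.** Extend $w$ to a compactly supported map on $\mathbb R^d$, by local reflections across $\partial\tilde\Omega$ and a partition of unity. The extension keeps the properties just listed, and $\mathcal H(J_w\cap\partial\Omega)=0$. For $z\in Y$, define on the lattice
$$y^z(x)=x+\sqrt\varepsilon\,\big(g(x)+w(x+\varepsilon z)\big).$$
This is admissible for small $\varepsilon$. Since translations are continuous in $L^1$, the average over $z$ of $\int_{\tilde\Omega}\min\{1,|(y^z-\mathrm{id})/\sqrt\varepsilon-u|\}$ tends to $0$.

Write $X=x+\varepsilon z$. Averaging over $z$ turns $\varepsilon^{d-1}\sum_x$ into $(\varepsilon|Y|)^{-1}\int dX$. Fix a large $L$ such that $\chi(F)=0$ for $|F|\ge L$. Call a bond $(x,x+\varepsilon v)$ in $\Omega$ *intact* if $[X,X+\varepsilon v]\cap J_w=\emptyset$, and *cut* otherwise. Call a cut bond *short* if its stretch is less than $L$.

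*Intact bonds.* For a.e. $z$, their stretch is $|\hat v+\sqrt\varepsilon\,p_\varepsilon(X)|$, where
$$p_\varepsilon(X)=\frac{g(x+\varepsilon v)-g(x)}{\varepsilon|v|}+\int_0^1\nabla w(X+s\varepsilon v)\hat v\,ds .$$
These functions are uniformly bounded and converge locally in measure to $\nabla u\,\hat v$. So the averaged energy of the intact bonds is at most $\int_\Omega\mathcal Q(e(u))+o(1)$.

*Cut bonds.* By (F6), the average of $\varepsilon^{d-1}$ times the number of cut $v$-bonds is at most
$$|Y|^{-1}\int_{J_w\cap\Omega}|v\cdot\nu|\,d\mathcal H+o(1).$$
Each one that is not short has potential at most $\sup_{r\ge L}W_v(r)$.

*Short bonds.* A short bond satisfies $|w(X+\varepsilon v)-w(X)|\le C_L\sqrt\varepsilon$. On a.e. line in direction $v$, the map $w$ has finitely many jumps, all nonzero, and is Lipschitz between them. So for small $\varepsilon$ this line carries no short bond. For every $\varepsilon$, the points $X$ of short bonds on the line have measure at most $\varepsilon|v|$ times the number of jumps. By dominated convergence, the average number of short bonds is $o(\varepsilon^{1-d})$.

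Now move all endpoints of short bonds to distant and mutually distant positions, so that every bond at a moved atom has stretch at least $L$. These atoms lie within $C\varepsilon$ of $J_w$, so they are not clamped. The affected bonds have averaged energy $o(1)$, and the affected simplices have averaged volume $o(1)$. After this change, each simplex in $\Omega$ either has gradient $I+O(\sqrt\varepsilon)$ or has an edge of stretch at least $L$. So the $\chi$-term vanishes.

The averaged energy therefore has upper limit at most $\mathcal E(u)+\gamma_L$, where $\gamma_L\to0$ as $L\to\infty$. The averaged distance in measure between the rescaled displacement and $u$ tends to $0$. Add to the energy a slowly diverging multiple of this distance, and choose $z=z_\varepsilon$ at which the sum does not exceed its average. A diagonal argument as $L\to\infty$ proves (R), and hence (c).

**Proof of (d).** Let $m$ be the infimum of $\mathcal E(u)$ subject to $u=g$ on $D$. By (c), the upper limit of the infima of the energies is at most $m<\infty$. By (a) and (b), every subsequence of almost minimizers has a further subsequence that converges to an admissible pair $(u,\mathcal P)$, and the lower limit of its energies is at least $\mathcal E(u,\mathcal P)\ge\mathcal E(u)\ge m$. Hence the infima converge to $m$, and $\mathcal E(u)=m$. This completes the proofs of Theorems 1 and 2. ∎
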